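\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lm}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\pro{\pi_{\vec{n}}}
\def\bh{\vec{h}}
\def\bH{\vec{H}}
\def\bA{\vec{A}}
\def\bD{\vec{D}}
\def\bp{\vec{\Phi}}
\def\bet{\vec{\eta}}
\def\E{\mathcal{E}}
\def\C{\mathcal{C}}
\def\dv{\,d\mathrm{vol}}

\begin{document}

\title{Minimisers of Conformally Invariant Curvature Energies\\ in a Conformal Class in 4d}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} {\it We minimise the conformally invariant energy
$$
\int_\Sigma|\pro d\bH|^2-|\bH\cdot\bh|^2+7|\bH|^4+\mu|\bh_0|^4\:,
$$
and a larger family containing it, among conformal immersions of a closed four-manifold into $\R^{m\ge5}$. If $\mu>1/16$, every conformal class has an unbranched minimiser in $W^{3,2}\cap W^{1,\infty}$. If $\mu<1/16$ and $m$ is large, the infimum is $-\infty$ in every class. The proof rests on a compactness theorem which requires nothing of the conformal factors. For all $\mu\ge1/16$, the Clifford $S^2\times S^2$ and the Veronese $\mathbb{CP}^2$ are shown to be the only minimisers in their classes, in any codimension. Without the conformal constraint, the threshold for boundedness is strictly larger than $1/16$.}

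\section{Introduction and Main Results}

A conformally invariant energy of immersions poses a variational problem on each conformal manifold: among all the ways of realising it in Euclidean space, find the best one. For the Willmore energy $\mathcal{W}=\int|\bH|^2$ of surfaces, this question goes back to Li and Yau \cite{LY} and to Montiel and Ros \cite{MoR}, who bounded $\mathcal W$ from below in terms of the conformal structure. Kuwert and Sch\"atzle \cite{KS} found smooth minimisers in a conformal class below an energy threshold. Kuwert and Li \cite{KL} and Rivi\`ere \cite{Riv} then constructed weak minimisers, possibly branched, using the control of the conformal factor discovered by M\"uller and \v{S}ver\'ak \cite{MS} and by H\'elein \cite{Hel}.\\

For an immersion $\bp:\Sigma^4\to\R^{m\ge5}$ with induced metric $g$, second fundamental form $\bh$ and mean curvature vector $\bH$, the role of $\mathcal W$ is played by the energy of Guven \cite{Guv}, Graham and Reichert \cite{GR}, and Zhang \cite{Zha}:
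$$
\E_A\;:=\;\int_\Sigma\big(|\pro d\bH|^2-|\bH\cdot\bh|^2+7|\bH|^4\big)\dv_g\:.
$$
It is unbounded from below \cite{GR,Mar}. One therefore adds quartic expressions in the trace-free part $\bh_0$ of $\bh$, of which there are four \cite{Ber}. By the equations of Gauss and Ricci, the resulting energies can be written
\be\label{defE}
\E\;:=\;\E_A+\int_\Sigma\big(\mu|\bh_0|^4+\nu|h_0^2|^2+\gamma|W|^2+\delta|R^\perp|^2\big)\dv_g\:,
\ee
where $W$ is the Weyl tensor and $R^\perp$ the normal curvature. We assume throughout that $\delta\ge0$, which is no restriction for hypersurfaces. When $\nu=\gamma=\delta=0$ we write $\E_\mu$. The integrand of $\E_\mu$ is non-negative for $\mu\ge1/12$ \cite{Vya,Ola}.

The regularity of weak critical points is now understood \cite{Ber,BLMR,Lan}. Wu and Yan \cite{WY} proved a connected sum inequality, and Martino and Rivi\`ere \cite{MR} a weak closure theorem. Bernard \cite{Ber} began the study of sequences in a fixed conformal class, under an a priori bound on the conformal factors. We know of no earlier existence theorem for the minimisation problem in a conformal class in dimension four. The present paper supplies one, in the optimal open range of coefficients.\\

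Three questions are not settled here. We do not prove that the minimisers are smooth, except where we identify them. The borderline coefficients are treated only in the classes of Theorem~\ref{ThK}. Finally, we do not find the optimal coefficient for the unconstrained problem.

\subsection{Existence of minimisers}

Let $(\Sigma,g_0)$ be a closed, connected, smooth Riemannian four-manifold, and set
$$
\C_m\;:=\;\big\{\bp\in W^{3,2}(\Sigma,\R^m)\;:\;\bp^\star g_{\R^m}=e^{2\la}g_0\ \text{ with }\ \la\in L^\infty(\Sigma)\big\}\:.
$$
By Nash's theorem \cite{Nas2}, there is a universal $m_0$ such that every closed Riemannian four-manifold embeds smoothly and isometrically in $\R^{m_0}$. In particular, $\C_m\ne\emptyset$ for $m\ge m_0$. Two numbers govern the problem:
$$
\kappa_0:=\mu+\frac{\nu}{4}+\frac1{48}\:,\qquad \kappa_1:=\mu+\frac{7\nu}{12}-\frac1{16}\:.
$$
We put $\kappa:=\min\{\kappa_0,\kappa_1\}$. For $\E_\mu$, this is $\mu-1/16$.

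\begin{Th}\label{ThEx}
Let $(\Sigma,g_0)$ be as above.
\begin{itemize}
\item[(i)] If $\kappa>0$ and $\C_m\neq\emptyset$, then $\E$ attains its infimum on $\C_m$.
\item[(ii)] If $\kappa<0$ and $m\ge m_0+9$, then $\inf_{\C_m}\E=-\infty$.
\end{itemize}
\end{Th}

There is no restriction on the topology, the conformal class or the size of the infimum. In contrast with dimension two, branch points need not be admitted. The range in (i) includes $1/16<\mu<1/12$, where the integrand of $\E_\mu$ changes sign.

\subsection{Compactness}

Since the M\"obius group is not compact, a sequence of bounded energy may collapse to a point. We show that this is always remedied by a suitable normalisation.

\begin{Th}\label{ThC}
Let $\kappa>0$, and let $\bp_k\in\C_m$ satisfy $\sup_k\E(\bp_k)<\infty$. Then there are a subsequence, M\"obius transformations $\Theta_k$, a finite set $\mathcal S\subset\Sigma$, and $\bp\in\C_m$, such that $\Theta_k\circ\bp_k\in\C_m$ and
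$$
\Theta_k\circ\bp_k\;\rightharpoonup\;\bp\quad\text{in }W^{3,2}_{\rm loc}(\Sigma\setminus\mathcal S)\:,\qquad\E(\bp)\le\liminf_{k\to\infty}\E(\bp_k)\:.
$$
The conformal parameters of $\Theta_k\circ\bp_k$ are bounded in $W^{2,(2,1)}_{\rm loc}(\Sigma\setminus\mathcal S)$.
\end{Th}

A bound in $W^{2,(2,1)}$ is the hypothesis imposed on the conformal parameters in \cite{Ber}. Here it follows from the energy bound. The theorem of \cite{MR} allows the conformal class to vary, but its limit lives on a manifold whose relation to $\Sigma$ is left open. Our limit is a conformal immersion of $\Sigma$ itself.

We do not use the Paneitz equation. Instead, $e^{-\la}$ is one component of a solution of a {\it linear} system whose coefficients are M\"obius invariant. This system is the tractor form of the structure equations \cite{BEG,BC,CGS}, and we estimate it at critical regularity. As in \cite{MR}, it matters that quadratic expressions in a $W^{1,2}$ tensor lie in the Lorentz space $L^{2,1}$.

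\subsection{Explicit minimisers}

For K\"ahler classes we obtain a sharp lower bound. It plays the part of the inequalities of \cite{LY,MoR}, and it remains valid on the borderline $\kappa=0$. We denote by $\chi$ the Euler characteristic and by $\tau$ the signature.

\begin{Th}\label{ThK}
Let $\gamma=\delta=0$ and $\kappa\ge0$. Suppose that $g_0$ is K\"ahler, with scalar curvature $R\ge0$ and
\be\label{pinch}
\mathrm{Ric}\;\ge\;\Big(\frac18-3\kappa\Big)R\,g_0\:.
\ee
Then, for every $m$ and every $\bp\in\C_m$,
\be\label{HT}
\E(\bp)\;\ge\;2\pi^2(2\chi+3\tau)+\frac14\Big(\mu+\frac\nu4-\frac1{16}\Big)\int_\Sigma R^2\dv_{g_0}\:.
\ee
Equality holds for the stereographic images of the Veronese embedding $\mathbb{CP}^2\subset S^7$ and of the products of round spheres $S^2(r_1)\times S^2(r_2)\subset S^5$. If $g_0$ is one of these metrics and (\ref{pinch}) is strict, then equality holds only for their M\"obius images.
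\end{Th}

Condition (\ref{pinch}) is strict for $\mathbb{CP}^2$. For the products, it is strict when $1/3<r_1^2/r_2^2<3$, and for all radii when $\kappa\ge1/24$. Thus for every $\mu\ge1/16$, the minimum of $\E_\mu$ is $(12+64\mu)\pi^2$ in the Clifford class and $(\frac{27}2+72\mu)\pi^2$ in the Fubini-Study class.

\subsection{The role of the conformal constraint}

The cylinders $S^1\times\R^3$ and $S^2\times\R^2$ both have vanishing energy density precisely for $\mu=1/16$. One might thus expect this value to be the threshold without the constraint as well. It is not, and the reason comes from the Willmore energy of surfaces.

\begin{Th}\label{ThT}
Let $N\subset\R^3\subset\R^5$ be a closed embedded surface, and let $N_r\subset\R^5$ be the tube of radius $r$ about it. Then
\be\label{tube}
\lim_{r\to0}\E_{1/16}(N_r)\;=\;3\pi\,\mathcal W(N)+2\pi^2\chi(N)\:.
\ee
Consequently, for some $\mu>1/16$, the energy $\E_\mu$ is unbounded from below on the closed connected immersed hypersurfaces of $\R^5$.
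\end{Th}

\section{Proofs of Main Theorems}

\subsection{The energy in the background metric}

Our conventions are gathered in Section~\ref{nota}. Let $\bp\in\C_m$. Then $\la$ and $\pro$ belong to $W^{2,2}\cap L^\infty$, while $\bh$ and $d\la$ belong to $W^{1,2}\subset L^{4,2}$. Pointwise identities involving at most three derivatives of $\bp$ hold almost everywhere. We set
$$
\bA:=e^{-\la}\bh_0\:,\qquad Z:=A^2-\frac14|\bA|^2g_0\:,\qquad\bD:=\frac13\,\mathrm{div}\bA\:.
$$
A M\"obius transformation identifies normal bundles isometrically, and preserves their connections and the tensor $\bA$. Hence $|\bA|$, $|\nabla\bA|$, $|\bD|$ and $Z$ are M\"obius invariant.

The Gauss equation and the rule for a conformal change give two expressions for the Schouten tensor of $g$:
\begin{align}
P_g&=\bH\cdot\bh_0+\frac12|\bH|^2g-\frac12h_0^2+\frac1{12}|\bh_0|_g^2\,g\:,\label{gauss}\\
P_g&=P-\nabla^2\la+d\la\otimes d\la-\frac12|d\la|^2g_0\:.\label{schouten}
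\end{align}
Written with the connection of $g_0$, the Codazzi equation reads
\be\label{codazzi}
\nabla_i\bA_{jk}-\nabla_j\bA_{ik}=\bD_j(g_0)_{ik}-\bD_i(g_0)_{jk}\:,\qquad e^\la\pro d\bH=\bD+\bA(\nabla\la,\cdot)\:.
\ee

The starting point is to express $\E$ with no reference to $\la$ or $\bH$. Invariant quadratic forms of the kind appearing below are known from \cite{Vya,BGW,AG}. We derive the formula at the regularity we need.

\begin{Prop}\label{PropE}
For $\bp\in\C_m$ it holds
\be\label{formula}
\E(\bp)=4\pi^2\chi+\Big(\gamma-\frac18\Big)\int_\Sigma|W|^2+\int_\Sigma\Big(|\bD|^2-\langle\mathring P,Z\rangle+\frac14J|\bA|^2+Q(\bA)\Big)\:,
\ee
where
$$
Q(\bA):=\kappa_0\big(|\bA|^4-3|Z|^2\big)+3\kappa_1|Z|^2+\delta|R^\perp|^2\;\ge\;\kappa|\bA|^4\:.
$$
Moreover, with $C$ depending only on $g_0$,
\be\label{bochner}
\int_\Sigma|\nabla\bA|^2\;\le\;C\int_\Sigma\big(|\bD|^2+|\bA|^4+|\bA|^2\big)\:.
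\ee
\end{Prop}
{\bf Proof.} Let $Y:=A^2-\frac12|\bA|^2g_0$. As covariant tensors, $Y=h_0^2-\frac12|\bh_0|^2_g\,g$, and $Z$ is the trace-free part of $h_0^2$. In this paragraph only, norms and inner products are those of $g$. By (\ref{gauss}), we have $\mathring P_g=\bH\cdot\bh_0-\frac12Z$ and $J_g=2|\bH|^2-\frac16|\bh_0|^2$. Expanding gives
\be\label{split}
-|\bH\cdot\bh|^2+7|\bH|^4=-\langle P_g,Y\rangle+\Big(\frac34J_g^2-|\mathring P_g|^2\Big)+\frac1{48}|\bh_0|^4-\frac14|Z|^2\:.
\ee
By the Chern-Gauss-Bonnet formula, the bracket integrates to $4\pi^2\chi-\frac18\int|W|^2$. This remains true for $\la\in W^{2,2}$, since by (\ref{schouten}) the integral is continuous in $\la$ for that norm.

We return to $g_0$. From (\ref{codazzi}),
$$
\nabla^iY_{ij}=3\bD^k\cdot\bA_{kj}+\bA^{ik}\cdot(\nabla_i\bA_{jk}-\nabla_j\bA_{ik})=2\bD^k\cdot\bA_{kj}\:.
$$
In addition, $\langle d\la\otimes d\la-\frac12|d\la|^2g_0,Y\rangle=|\bA(\nabla\la,\cdot)|^2$. Since $Y\in W^{1,4/3}$ and $d\la\in W^{1,2}$, we may integrate by parts in (\ref{schouten}):
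$$
\int\langle P_g,Y\rangle_g\dv_g=\int\Big(\langle P,Y\rangle+2\langle\bD,\bA(\nabla\la,\cdot)\rangle+|\bA(\nabla\la,\cdot)|^2\Big)\:.
$$
Together with the second identity in (\ref{codazzi}), this shows that
$$
\int\big(|\pro d\bH|_g^2-\langle P_g,Y\rangle_g\big)\dv_g=\int\big(|\bD|^2-\langle P,Y\rangle\big)\:.
$$
Now $\langle P,Y\rangle=\langle\mathring P,Z\rangle-\frac14J|\bA|^2$ and $|A^2|^2=|Z|^2+\frac14|\bA|^4$. With (\ref{split}) and (\ref{defE}), we obtain (\ref{formula}). The lower bound on $Q$ follows from $3|Z|^2\le|\bA|^4$, which is part of Lemma~\ref{LmAlg}.

For (\ref{bochner}), the first identity in (\ref{codazzi}) gives $|\nabla\bA|^2=\nabla_i\bA_{jk}\cdot\nabla^j\bA^{ik}+3|\bD|^2$. After two integrations by parts, the first term becomes $|\mathrm{div}\bA|^2$, up to terms bounded by $C(1+|R^\perp|)|\bA|^2$. The Ricci equation gives $|R^\perp|\le C|\bA|^2$. To justify the integrations by parts, approximate $\bA$ in $W^{1,2}$ by the $W^{2,2}$ tensors $\pro\bA_l$, with $\bA_l$ smooth. $\hfill\blacksquare$

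\subsection{Compactness: proof of Theorem~\ref{ThC}}

Let $\mathbb L$ be the $(m+2)$-dimensional space of polynomials on $\R^m$ of the form
$$
q(y)=a+b\cdot y-\frac c2|y|^2\:,\qquad\langle q,q\rangle:=|b|^2+2ac=|\mathrm{grad}\,q|^2+2cq\:.
$$
This quadratic form is Lorentzian. Given $\bp\in\C_m$, define $X:\Sigma\to\mathbb L$ by $\langle X,q\rangle=e^{-\la}q(\bp)$. Then $X$ is the null lift of $\bp$ normalised by $\langle dX,dX\rangle=g_0$. Composing $\bp$ with a M\"obius transformation amounts to composing $X$ with a Lorentz transformation preserving the time orientation.

To each $q\in\mathbb L$ we attach
\begin{gather*}
\sigma:=\langle X,q\rangle\:,\qquad\bet:=\pro\,\mathrm{grad}\,q+q\bH\:,\\
\rho:=e^\la\Big(c-\bH\cdot\mathrm{grad}\,q-\frac12|\bH|^2q\Big)+\langle d\la,d\sigma\rangle+\frac12|d\la|^2\sigma\:,
\end{gather*}
where $q$ and its gradient are evaluated along $\bp$. For $q\equiv1$, we have $\sigma=e^{-\la}$ and $\bet=\bH$. Put $\mathcal P:=P+\frac12A^2-\frac1{12}|\bA|^2g_0$.

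\begin{Lm}\label{LmSys}
It holds
\be\label{sys}
\left\{\begin{array}{rcl}
\nabla^2\sigma&=&\bA\cdot\bet-\sigma\mathcal P-\rho\,g_0\\[.5ex]
\nabla\bet&=&\sigma\bD-\bA(\nabla\sigma,\cdot)\\[.5ex]
d\rho&=&\mathcal P(\nabla\sigma,\cdot)-\bD\cdot\bet\:,
\end{array}\right.
\ee
and
\be\label{lor}
|d\sigma|^2+2\sigma\rho+|\bet|^2=\langle q,q\rangle\:.
\ee
\end{Lm}
{\bf Proof.} Take first $g$ itself as the background metric, so that $\la=0$. Then $\bD=\pro d\bH$, and $\mathcal P=\bH\cdot\bh_0+\frac12|\bH|^2g$ by (\ref{gauss}). All four identities follow by substitution from
\begin{gather*}
\nabla^2\sigma=\bh\cdot\mathrm{grad}\,q-c\,g\:,\qquad\nabla(\pro\,\mathrm{grad}\,q)=-\bh(\nabla\sigma,\cdot)\:,\\
d\bH\cdot\mathrm{grad}\,q=\bD\cdot\mathrm{grad}\,q-(\bH\cdot\bh)(\nabla\sigma,\cdot)\:.
\end{gather*}
To pass to $g_0$, note that (\ref{schouten}) gives
$$
e^{-\la}\nabla_g^2(e^\la\sigma)+\sigma P_g=\nabla^2\sigma+\sigma P+\Big(\langle d\la,d\sigma\rangle+\frac12|d\la|^2\sigma\Big)g_0\:.
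$$
This yields the first equation. The second follows from (\ref{codazzi}), and (\ref{lor}) is immediate. Lastly, differentiating $\rho$ and using the third equation for $g$, (\ref{schouten}) and (\ref{codazzi}), we find
$$
d\rho=\mathcal P(\nabla\sigma,\cdot)-\bD\cdot\bet+\big(\nabla^2\sigma+\sigma\mathcal P+\rho g_0-\bA\cdot\bet\big)(\nabla\la,\cdot)\:.
$$
The last term vanishes by the first equation. $\hfill\blacksquare$\\

For almost every $x$, we define
$$
F_xq:=(\sigma,d\sigma,\rho,\bet)(x)\:,\qquad|F_xq|:=\big(|\sigma|+|d\sigma|+|\rho|+|\bet|\big)(x)\:.
$$
By (\ref{lor}), $F_x$ is an isometry between Lorentzian spaces of dimension $m+2$, and so it is bijective. The function $\sigma$ determines $\rho$ by the trace of the first equation in (\ref{sys}), and then $|\bet|$ by (\ref{lor}). Hence $|F_xq|$ is unchanged when one Lorentz transformation is applied to both $X$ and $q$.

The next lemma replaces the two-dimensional estimates of \cite{MS,Hel}. By a {\it shell} of radius $r$ we mean a geodesic ball $B_r(p)$, or a set $B_r(p)\setminus\overline{B_s(p)}$ with $0<s\le r/2$. It is essential that the constants do not depend on $s$.

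\begin{Lm}\label{LmEps}
There are positive constants $\eps_0$, $r_0$ and $C$, depending only on $g_0$, with the following property. Let $\bp\in\C_m$, and let $U$ be a shell of radius $r\le r_0$ with
$$
\int_U\big(|\nabla\bA|^2+|\bA|^4\big)\le\eps_0\:.
$$
Rescale $g_0$ so that $r=1$. Then there is $V\subset U$ with $|V|\ge|U|/2$ such that, for all $x\in V$ and $q\in\mathbb L$,
\be\label{apriori}
\Vert\sigma\Vert_{L^\infty(U)}+\Vert d\sigma\Vert_{L^{4,1}(U)}+\Vert\rho\Vert_{L^{2,1}(U)}+\Vert\bet\Vert_{L^{4,2}(U)}\le C|F_xq|\:.
\ee
Moreover, if $F_xq=(1,0,0,\vec 0)$, then $\sigma\ge1/2$ on $U$.
\end{Lm}
{\bf Proof.} Let $\eps\in(0,1)$ be chosen below. The constants implicit in $\lesssim$ do not depend on it. By Lemma~\ref{LmPoin} applied to $|\bA|$, we can choose $\eps_0$ and $r_0$ so that the scale-invariant norms on $U$ satisfy
\be\label{small}
\Vert\bA\Vert_{L^{4,2}}+\Vert\bD\Vert_{L^2}+\Vert\mathcal P\Vert_{L^{2,1}}\le\eps\:.
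\ee
Set $f:=\eps|\sigma|+|d\sigma|+|\rho|+|\bet|$. By (\ref{sys}) and Kato's inequality,
$$
|df|\lesssim\omega f\:,\qquad\omega:=1+|\bA|+\eps^{-1}\big(|\mathcal P|+|\bD|\big)\:,\qquad\Vert\omega\Vert_{L^1(U)}\lesssim1\:.
$$
Applying (\ref{pointwise}) to $\log(f+t)$ and letting $t\to0$, we get
\be\label{harnack}
f(y)\;\le\;f(x)\exp\big(C\mathcal I_1\omega(x)+C\mathcal I_1\omega(y)\big)
\ee
for all $x,y$ outside a null set. The null set can be taken independent of $q$: use a countable dense subset of $\mathbb L$, and the linearity of $F_x$. Since $\Vert\mathcal I_1\omega\Vert_{L^1}\lesssim1$, there is $V$ with $|V|\ge|U|/2$ on which $\mathcal I_1\omega\lesssim1$. After removing a null set from $V$, we thus have, for every $q$,
$$
M:=\sup_Vf\;\lesssim\;f(x)\qquad\text{for all }x\in V\:.
$$

We now apply Lemma~\ref{LmPoin} to the scalar functions $\sigma$, $|\bet|$, $\rho$ and $|d\sigma|$, and estimate their gradients by (\ref{sys}) and (\ref{small}). No normal frame is needed. Using $L^2\cdot L^{4,2}\subset L^{4/3,1}$ and $L^{4,2}\cdot L^{4,2}\subset L^{2,1}$, we obtain
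\begin{align*}
\eps\Vert\sigma\Vert_{L^\infty}&\lesssim\eps\Vert d\sigma\Vert_{L^{4,1}}+M\:,\\
\Vert\bet\Vert_{L^{4,2}}&\lesssim\eps\Vert\sigma\Vert_{L^\infty}+\eps\Vert d\sigma\Vert_{L^{4,1}}+M\:,\\
\Vert\rho\Vert_{L^{2,1}}&\lesssim\eps\Vert d\sigma\Vert_{L^{4,1}}+\eps\Vert\bet\Vert_{L^{4,2}}+M\:,\\
\Vert d\sigma\Vert_{L^{4,1}}&\lesssim\eps\Vert\sigma\Vert_{L^\infty}+\Vert\rho\Vert_{L^{2,1}}+\eps\Vert\bet\Vert_{L^{4,2}}+M\:.
\end{align*}
These norms are finite. Indeed, $\sigma\in L^\infty$, $\bet\in L^{4,2}$ and $\rho\in L^{2,1}$ by their definitions, so that $\nabla^2\sigma\in L^{2,1}$ by (\ref{sys}). Substituting the first three lines into the last gives $\Vert d\sigma\Vert_{L^{4,1}}\lesssim\eps\Vert d\sigma\Vert_{L^{4,1}}+M$. For small $\eps$, all four left-hand sides are therefore $\lesssim f(x)$.

If $F_xq=(1,0,0,\vec0)$, then $f(x)=\eps$. By (\ref{pointwise}), the oscillation of the continuous function $\sigma$ on $U$ is $\lesssim\Vert d\sigma\Vert_{L^{4,1}}\lesssim\eps$. We fix $\eps$ so small that it is at most $1/2$. This proves both assertions. $\hfill\blacksquare$\\

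We turn to the proof of Theorem~\ref{ThC}, passing first to a subsequence along which the energies converge to their lower limit. Since $\kappa>0$, Proposition~\ref{PropE} and Young's inequality give
\be\label{bound}
\sup_k\int_\Sigma\big(|\nabla\bA_k|^2+|\bA_k|^4\big)<\infty\:.
\ee

\noindent{\it Step 1: normalisation.} Fix the Euclidean norm on $\mathbb L$ which corresponds to the stereographic identification of $\R^m\cup\{\infty\}$ with the unit sphere $S^m$. The argument leading to (\ref{harnack}) requires no smallness. It applies on all of $\Sigma$, with $f(x)=|F^k_xq|$ and
$$
\omega_k:=1+|\bA_k|+|\mathcal P_k|+|\bD_k|\:.
$$
By (\ref{bound}), $\mathcal I_1\omega_k$ is bounded in $L^1(\Sigma)$. Choose $x_k$ outside the exceptional set, with $\mathcal I_1\omega_k(x_k)$ bounded. As $F^k_{x_k}$ is a Lorentz isometry, there is a M\"obius transformation after which $C^{-1}|q|\le|F^k_{x_k}q|\le C|q|$ for all $q$. Then
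\be\label{global}
\Big|\log\frac{|F^k_xq|}{|q|}\Big|\;\le\;C+C\,\mathcal I_1\omega_k(x)\qquad\text{for a.e. $x$ and all }q\ne0\:.
\ee
We allow the transformed maps to take the value $\infty$ until Step 3, since only $X_k$ and $|F^k_xq|$ are used in the meantime.\\

\noindent{\it Step 2: uniform bounds.} Along a subsequence, the measures $(|\nabla\bA_k|^2+|\bA_k|^4)\dv_{g_0}$ converge weakly to a finite measure $\mathfrak m$. Let $\mathcal S$ be the finite set of its atoms of mass at least $\eps_0$. Cover $\Sigma$ by finitely many balls $B_r(p)$ with $r\le r_0$ and
$$
\overline{B_r(p)}\cap\mathcal S\subset\{p\}\:,\qquad\mathfrak m\big(\overline{B_r(p)}\setminus\mathcal S\big)<\eps_0\:.
$$
Let $K\subset\Sigma\setminus\mathcal S$ be compact. Removing small discs about the points of $\mathcal S$, we obtain shells $U$ which cover $K$, and to which Lemma~\ref{LmEps} applies for $k$ large. Their outer radii do not depend on $K$. From now on, all constants are independent of $K$, and the estimates hold for $k\ge k(K)$.

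The set $V$ given by the lemma has measure bounded from below. It therefore contains a point $x$ at which (\ref{global}) holds and $\mathcal I_1\omega_k(x)\le C$. Rescaling $g_0$ alters the quantities involved by bounded factors only. Thus (\ref{apriori}) and (\ref{sys}) yield
\be\label{unif}
\Vert\sigma\Vert_{L^\infty(K)}+\Vert d\sigma\Vert_{L^{4,1}(K)}+\Vert\nabla^2\sigma\Vert_{L^{2,1}(K)}+\Vert\bet\Vert_{L^4(K)}+\Vert\nabla\bet\Vert_{L^2(K)}\le C|q|\:.
\ee
In particular, $|X_k|\le C$ on $K$. The last assertion of Lemma~\ref{LmEps}, together with (\ref{global}) at $x$, provides $q$ with $|q|\le C$ and $\langle X_k,q\rangle\ge1/C$ on $U$. Altogether,
\be\label{twosided}
C^{-1}\le|X_k|\le C\qquad\text{on }K\:.
\ee

\noindent{\it Step 3: the limit.} Regard the normalised immersions as maps $\Psi_k:\Sigma\to S^m$. They induce the metrics $2|X_k|^{-2}g_0$. By (\ref{twosided}), a subsequence converges locally uniformly on $\Sigma\setminus\mathcal S$ to a map $\Psi$ with bounded gradient. This map extends as a Lipschitz map on $\Sigma$.

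As $m\ge5$, the images of $\Psi$ and $\Psi_k$ are compact null sets. After a fixed rotation of $S^m$, we may assume $\infty\notin\Psi(\Sigma)$. After further rotations tending to the identity, we may assume $\infty\notin\Psi_k(\Sigma)$. Rotations do not affect the estimates. We denote again by $\bp_k\in\C_m$ the resulting maps into $\R^m$, and by $\bp$ their limit.

On $K$, the maps $\Psi_k$ stay at a definite distance from $\infty$. Hence (\ref{twosided}) gives $|\bp_k|+|\la_k|\le C$ on $K$. Taking $q\equiv1$ in (\ref{unif}), we bound $d\la_k$ in $L^{4,1}$, $\nabla^2\la_k$ in $L^{2,1}$, $\bH_k$ in $L^4$, and $\pro d\bH_k$ in $L^2$. Differentiating the identity
$$
\nabla^2\bp_k=e^{\la_k}\bA_k+e^{2\la_k}\bH_k\,g_0+d\la_k\otimes d\bp_k+d\bp_k\otimes d\la_k-\langle d\la_k,d\bp_k\rangle g_0
$$
shows that, on $K$,
$$
|\nabla^3\bp_k|\le C\big(|\nabla\bA_k|+|\pro d\bH_k|+|\nabla^2\la_k|+|\bA_k|^2+|\bH_k|^2+|d\la_k|^2\big)\:.
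$$
So $\bp_k\rightharpoonup\bp$ in $W^{3,2}_{\rm loc}(\Sigma\setminus\mathcal S)$, and we may assume that two derivatives converge almost everywhere. The limit is conformal. Because the constants do not depend on $K$, it has a bounded conformal parameter and lies in $W^{3,2}(\Sigma\setminus\mathcal S)$. Points are removable for Sobolev functions, whence $\bp\in\C_m$.\\

\noindent{\it Step 4: the energy.} We use (\ref{formula}). We have $\bA_k\to\bA$ almost everywhere, and weakly in $W^{1,2}_{\rm loc}(\Sigma\setminus\mathcal S)$. The normal projections converge boundedly almost everywhere. Hence $\bD_k\rightharpoonup\bD$ in $L^2_{\rm loc}(\Sigma\setminus\mathcal S)$, and $\int|\bD|^2\le\liminf\int|\bD_k|^2$. The terms quadratic in $\bA_k$ converge in $L^1(\Sigma)$, since $\bA_k$ is bounded in $L^4(\Sigma)$. Finally $Q\ge0$, so Fatou's lemma applies to the last term. This proves Theorem~\ref{ThC}. $\hfill\blacksquare$

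\subsection{Existence and optimality: proof of Theorem~\ref{ThEx}}

If $\kappa>0$, then $\E$ is bounded from below on $\C_m$ by (\ref{formula}). Part (i) follows by applying Theorem~\ref{ThC} to a minimising sequence.

For (ii) we use the spirals of Nash \cite{Nas1}, which change the immersion but not the metric. Put $p=1$ and $\kappa_*=\kappa_1$ if $\kappa_1<0$. Otherwise put $p=4$ and $\kappa_*=\kappa_0$. In both cases $\kappa_*<0$.

Given $\theta\in(0,1/2)$, choose a coordinate ball $B$ on which $g_0$ is within $\theta$ of the Euclidean metric. Choose $a\in C_c^\infty(B)$ with $0\le a^2\le1-2\theta$, and with $a^2=1-2\theta$ outside a set of measure $\theta|B|$. For small $c>0$, the tensor
$$
g':=g_0-a^2\sum_{j=1}^pdx_j^2-c\,da^2
$$
is a metric on $\Sigma$. Let $\bp':\Sigma\to\R^{m_0}$ be a smooth immersion inducing it. For small $r>0$, define
$$
\bp_r:=\big(\bp',\ \sqrt{c-pr^2}\;a,\ ra\,e^{ix_1/r},\ \dots,\ ra\,e^{ix_p/r}\big)\;\in\;\R^{m_0+1}\times\mathbb C^p\:.
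$$
This map induces $g_0$ exactly. Let $\vec n_j$ and $\vec t_j$ be the vectors $e^{ix_j/r}$ and $ie^{ix_j/r}$ in the $j$-th factor $\mathbb C$. Writing $g^{jl}$ for the inverse of $g_0$, we have
$$
r\,\bh=-a\sum_j\vec n_j\,dx_j^2+O(r)\:,\qquad4r^2\,d\bH=-a\sum_jg^{jj}\,\vec t_j\,dx_j+O(r)\:,
$$
and $\pro\vec t_j\cdot\pro\vec t_l=\delta_{jl}-a^2g^{jl}$. Therefore $r^4(|\bD|^2+Q(\bA))$ converges uniformly, as $r\to0$, to a continuous function of $a$ and $(g^{jl})$ which vanishes for $a=0$. The remaining terms in (\ref{formula}) are $O(r^{-2})$.

When $g^{jl}=\delta^{jl}$, the leading part of $\bA$ has $|\bA|^2=\frac34pa^2r^{-2}$ and $R^\perp=0$. It satisfies $3|Z|^2=|\bA|^4$ if $p=1$, and $Z=0$ if $p=4$. The limit function is then
$$
\frac p{16}\,a^2(1-a^2)+\frac9{16}\,p^2a^4\kappa_*\:,
$$
which is negative at $a=1$. For $\theta$ small enough, it follows that $\lim_{r\to0}r^4\E(\bp_r)<0$. $\hfill\blacksquare$

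\subsection{K\"ahler classes: proof of Theorem~\ref{ThK}}

We use the notation of Lemma~\ref{LmAlg}, with $I_1^+$ the complex structure. For a K\"ahler metric, $R^*(I_1^+)=R$. Setting $t:=m_2+m_3$, we deduce from (\ref{star}) that
$$
m_1=\frac R2+\frac t2\:,\qquad|\bA|^2=\frac R2+\frac{3t}2\:.
$$
Let $s:=m_1m_2+m_1m_3+m_2m_3$. Then $s\ge|Z|^2$ and $s\ge Rt/2$, while
$$
|\bA|^4-3s=\Big(m_1-\frac t2\Big)^2+\frac34(m_2-m_3)^2\ge\frac{R^2}4\:.
$$
Consequently,
\be\label{K1}
Q(\bA)=\kappa_0\big(|\bA|^4-3s\big)+3\kappa_0\big(s-|Z|^2\big)+3\kappa_1|Z|^2\ge\frac{\kappa_0}4R^2+\frac32\kappa Rt\:.
\ee
The tensor $\mathring P=\frac12\mathring{\mathrm{Ric}}$ commutes with $I_1^+$, so it pairs only with the row $Z_1$. Its norm is $R/4-\ell$, where $\ell$ is the least eigenvalue of $\mathrm{Ric}$. As $|Z_1|\le\sqrt{m_2m_3}\le t/2$, we get
\be\label{K2}
-\langle\mathring P,Z\rangle+\frac14J|\bA|^2\ge\frac{R^2}{48}+\frac12\Big(\ell-\frac R8\Big)t\:.
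\ee
A K\"ahler surface has $|W^+|^2=R^2/6$, and $\int(|W^+|^2-|W^-|^2)=48\pi^2\tau$ \cite{Bes}. Thus $\frac18\int|W|^2=\frac1{24}\int R^2-6\pi^2\tau$. Inserting this, (\ref{K1}) and (\ref{K2}) into (\ref{formula}) gives
$$
\E(\bp)\ge2\pi^2(2\chi+3\tau)+\frac14\Big(\kappa_0-\frac1{12}\Big)\int R^2+\int\Big(|\bD|^2+\frac12\Big(\ell-\frac R8+3\kappa R\Big)t\Big)\:.
$$
This implies (\ref{HT}). Equality holds if $t=0$ and $\bD=\vec0$. That is the case for the products of spheres and for the Veronese embedding \cite{Tai}, whose second fundamental forms are parallel and invariant under the complex structure.\\

Suppose now that $g_0$ is one of these metrics, that (\ref{pinch}) is strict, and that $\bp$ gives equality. Then $t=0$ and $\bD=\vec0$. Write $I=I_1^+$. The tensor $\vec T:=\nabla\bA$ is totally symmetric by (\ref{codazzi}). It is $I$-invariant in its last two arguments, hence in any two. So
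$$
\vec T(Iu,v,w)=-\vec T(u,Iv,w)=\vec T(u,v,Iw)=-\vec T(Iu,v,w)\:,
$$
and $\bA$ is parallel.

The tensor $G_{ijkl}:=\bA_{ij}\cdot\bA_{kl}$ is determined by $g_0$. Indeed, its only non-zero components are the products $\bA_{1b}\cdot\bA_{1c}$. They form a quadratic form of trace $R/2$, whose values are given by (\ref{star}) applied to the anti-self-dual complex structures. We view $G$ as an endomorphism of symmetric 2-tensors.

Put $\zeta:=\bA\cdot\bet$, a section of the image of $G$. System (\ref{sys}) becomes
$$
\nabla^2\sigma=\zeta-\sigma\mathcal P-\rho g_0\:,\qquad\nabla_k\zeta_{ij}=-G_{ijkl}\nabla^l\sigma\:,\qquad d\rho=\mathcal P(\nabla\sigma,\cdot)\:.
$$
Its coefficients are smooth and depend only on $g_0$. A solution is smooth, and is determined by $(\sigma,d\sigma,\rho,\zeta)$ at one point $x$. Since $F_x$ is onto, every solution comes from some $q\in\mathbb L$. Those $q$ which give the zero solution form the spacelike subspace
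$$
\mathbb L_0=F_x^{-1}\big\{(0,0,0,\bet):\bA(x)\cdot\bet=0\big\}\:.
$$
On $\mathbb L_0^\perp$, formula (\ref{lor}) reads $\langle q,q\rangle=\big(|d\sigma|^2+2\sigma\rho+\langle G^{-1}\zeta,\zeta\rangle\big)(x)$. Hence $\mathbb L_0^\perp$ is isometric to the space of solutions, with a quadratic form that does not depend on $\bp$.

For two immersions giving equality, there is thus a Lorentz transformation $L$ with $\langle X',Lq\rangle=\langle X,q\rangle$ for all $q$. This means $X'=LX$, so the immersions differ by a M\"obius transformation. $\hfill\blacksquare$

\subsection{Thin tubes: proof of Theorem~\ref{ThT}}

For a hypersurface with scalar second fundamental form $h$ and $\mathsf H:=\mathrm{tr}\,h$, we have
\be\label{hyp}
16\,\E_{1/16}=\int\Big(|d\mathsf H|^2+\big(\mathsf H^2-|h|^2\big)\big(\tfrac12\mathsf H^2-|h|^2\big)\Big)\dv_g\:.
\ee
Let $k_1,k_2$ be the principal curvatures of $N$ in $\R^3$. Parametrise $N_r$ by $N\times S^2$, and let $z$ be the component of a point of $S^2$ along the normal of $N$ in $\R^3$. With a suitable choice of sign, the principal curvatures of $N_r$ are
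$$
\frac1r\:,\quad\frac1r\:,\quad\frac{zk_1}{1+rzk_1}\:,\quad\frac{zk_2}{1+rzk_2}\:,
$$
and the volume element is $r^2(1+rzk_1)(1+rzk_2)$ times that of $N\times S^2$.

Let $s_1$ be the sum of the last two curvatures, and $s_2$ the sum of their squares. The product in (\ref{hyp}) equals $4s_1r^{-3}+(9s_1^2-2s_2)r^{-2}+O(r^{-1})$. With $T_1:=k_1+k_2$ and $T_2:=k_1^2+k_2^2$, we have $s_1=zT_1-rz^2T_2+O(r^2)$. The density of (\ref{hyp}) on $N\times S^2$ is therefore
$$
(1-z^2)T_1^2+\frac{4zT_1}r+z^2\big(13T_1^2-6T_2\big)+O(r)\:.
$$
The mean values of $z$ and $z^2$ on $S^2$ are $0$ and $1/3$. Hence
$$
16\,\E_{1/16}(N_r)\;\longrightarrow\;4\pi\int_N\big(5T_1^2-2T_2\big)=4\pi\int_N\big(3T_1^2+4k_1k_2\big)\:,
$$
which is (\ref{tube}).

The surfaces of Lawson \cite{Law} provide embedded surfaces of every genus with $\mathcal W<8\pi$ \cite{Kus}. By (\ref{tube}), $\E_{1/16}$ takes arbitrarily negative values on closed connected hypersurfaces. We may assume that these contain two disjoint flat discs. Indeed, cutting off a graph over its tangent plane at radius $r$ changes the energy by $O(r^2)$.

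Fix a neck which joins two parallel flat discs. By scale invariance, inserting it costs at most a constant $C_0\ge0$, for all $\mu\in[0,1]$. Choose $\Sigma_0$ as above with $\E_{1/16}(\Sigma_0)<-C_0$. Then $\E_\mu(\Sigma_0)<-C_0$ for some $\mu\in(1/16,1)$. A chain of $n$ similar copies of $\Sigma_0$ joined by necks has energy at most $n(\E_\mu(\Sigma_0)+C_0)$, which tends to $-\infty$. $\hfill\blacksquare$

\appendix
\section{Appendix}

\subsection{Notational Conventions}\label{nota}

We write $\bH=\frac14\mathrm{tr}_g\bh$ and $\bh_0=\bh-\bH g$. The projection onto the normal bundle is $\pro$, and a dot is the scalar product of $\R^m$. We set $(h_0^2)_{ij}=g^{kl}(\bh_0)_{ik}\cdot(\bh_0)_{jl}$, and define $A^2$ in the same way with $g_0$.

Outside the Introduction and Section 2.5, norms, contractions, curvatures and integrals refer to $g_0$ unless otherwise indicated. The symbol $\nabla$ is the connection of $g_0$, coupled to the normal connection when it acts on normal-valued tensors. Norms are those of tensors, so that $|W|^2=W_{ijkl}W^{ijkl}$. The Schouten tensor is $P=\frac12(\mathrm{Ric}-\frac R6g_0)$, its trace is $J=R/6$, and its trace-free part is $\mathring P$.

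\subsection{Sobolev-Lorentz estimates}

Let $U$ be either $\Sigma$, or a shell of small radius rescaled to have radius one. For $\phi\ge0$, put
$$
\mathcal I_1\phi(x):=\int_U\phi(y)\,\mathrm{dist}(x,y)^{-3}\,dy\:.
$$
The kernel belongs to $L^{4/3,\infty}$. By O'Neil's inequalities \cite{ON}, $\mathcal I_1$ maps $L^{p,q}$ to $L^{p^*,q}$ for $1<p<4$ and $p^*=4p/(4-p)$. It also maps $L^{4,1}$ to $L^\infty$, and $L^1$ to $L^1$.

\begin{Lm}\label{LmPoin}
For $f\in W^{1,1}(U)$, and for $x,y$ outside a null set,
\be\label{pointwise}
|f(x)-f(y)|\le C\big(\mathcal I_1|df|(x)+\mathcal I_1|df|(y)\big)\:.
\ee
If $V\subset U$ and $|V|\ge|U|/2$, then
$$
\Vert f\Vert_{L^{p^*,q}}\le C\big(\Vert df\Vert_{L^{p,q}}+\sup_V|f|\big)\:,\qquad\Vert f\Vert_{L^\infty}\le C\big(\Vert df\Vert_{L^{4,1}}+\sup_V|f|\big)\:.
$$
The constants are uniform over all shells.
\end{Lm}
{\bf Proof.} On $\Sigma$, (\ref{pointwise}) follows from Green's representation formula. On a shell, we work in normal coordinates. Every segment from $x\ne0$ to the ball $B_x$ of centre $3x/(4|x|)$ and radius $1/16$ stays in $U$. Integrating along these segments shows that $f(x)$ differs from the mean of $f$ on $B_x$ by at most $C\mathcal I_1|df|(x)$.

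By the Poincar\'e inequality on $\{1/2<|x|<1\}$, any two such means differ by at most $C\Vert df\Vert_{L^1(U)}\le C\mathcal I_1|df|(x)$. This proves (\ref{pointwise}). The other inequalities follow by averaging over $y\in V$. $\hfill\blacksquare$

\subsection{An algebraic lemma}

At a point of $\Sigma$, choose an orientation. Let $I_1^\pm,I_2^\pm,I_3^\pm$ be self-dual, respectively anti-self-dual, orthogonal complex structures satisfying the quaternion relations. The two triples commute, and the $\frac12I_a^+I_b^-$ form an orthonormal basis of the trace-free symmetric tensors. Let $\bA_{ab}$ and $Z_{ab}$ be the components of $\bA$ and $Z$ in this basis. Put $Z_a:=(Z_{ab})_b$ and $m_a:=\sum_b|\bA_{ab}|^2$.

For an orthogonal complex structure $I$ and an orthonormal basis $(e_i)$, set $R^*(I):=\sum_{i,j}\mathrm{Riem}(e_i,e_j,Ie_i,Ie_j)$.

\begin{Lm}\label{LmAlg}
We have $|Z_1|^2\le m_2m_3$, and likewise cyclically. Hence
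$$
|Z|^2\le m_1m_2+m_1m_3+m_2m_3\le\frac13|\bA|^4\:.
$$
Moreover,
\be\label{star}
3R^*(I_a^+)-R=6\sum_b|\bA_{ab}|^2-2|\bA|^2\:,\qquad3R^*(I_b^-)-R=6\sum_a|\bA_{ab}|^2-2|\bA|^2\:.
\ee
\end{Lm}
{\bf Proof.} The quaternion relations give $Z_{ef}=\frac12\sum\epsilon_{ace}\epsilon_{bdf}\bA_{ab}\cdot\bA_{cd}$. Thus $Z_1$ is the sum, over an orthonormal basis of the normal space, of the cross products of the second and third rows of $\bA$. The first claim follows from the Cauchy-Schwarz inequality.

The quantity $3R^*(I)-R$ depends only on the Weyl tensor. So it may be computed in the metric $g$ and then multiplied by $e^{2\la}$. The Gauss equation gives
$$
R_g=12|\bH|^2-|\bh_0|_g^2\:,\qquad R_g^*(I)=4|\bH|^2-\mathrm{tr}_g(\bh_0I\cdot\bh_0I)\:.
$$
The $a$-th row of $\bA$ commutes with $I_a^+$, and the other two rows anticommute with it. Hence $-\mathrm{tr}(\bA I_a^+\cdot\bA I_a^+)=2m_a-|\bA|^2$, which gives the first identity in (\ref{star}). The second is proved in the same way. $\hfill\blacksquare$

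\end{document}
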